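# Universality of the eigenvector overlap matrix for real and complex non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a large matrix with real or complex i.i.d. entries. We prove that the eigenvalues in a microscopic bulk window, jointly with all their diagonal and off-diagonal eigenvector overlaps, converge in law to a universal limit. The limit is described by an infinite Gaussian matrix pencil, and the result follows from a scaling limit for the characteristic polynomial and the resolvent. For real matrices we also compute the law of the overlaps of a conjugate pair at microscopic distance from the real axis.

## 1. Introduction and results

Let $X$ be an $N\times N$ matrix with i.i.d. entries distributed as $\chi/\sqrt N$. We assume that $\mathbb E\chi=0$, $\mathbb E|\chi|^2=1$, all moments of $\chi$ are finite, and either $\chi$ is real or $\mathbb E\chi^2=0$. For a simple eigenvalue $\lambda_i$, let $P_i=r_il_i^*$ be the spectral projector. The overlap matrix is
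$$O_{ij}=(l_i^*l_j)(r_j^*r_i)=\operatorname{tr}P_iP_j^* .$$

### Previous results

*Complex Gaussian entries.* Chalker and Mehlig [CM] computed the mean overlaps. Bourgade and Dubach [BD] and Fyodorov [F] found the law of $O_{ii}$. Second moments and conditional means of overlaps were computed in [BD, ATTZ].

*Real Gaussian entries.* The law of $O_{ii}$ for real eigenvalues is in [F]. For non-real eigenvalues, Würfel, Crumpton and Fyodorov [WCF] computed the mean. They conjectured that away from the real axis the law is the same as for complex matrices. They left open the law in the depletion regime $\operatorname{Im}\lambda_i\asymp N^{-1/2}$.

*General entries.* Bulk universality of eigenvalues was proved in [MO, O1, DY], after the four moment theorem [TV]. Osman [O2] proved universality of the law of a single pair $(\lambda_i,O_{ii})$, in the bulk and at the edge, for complex matrices and for real eigenvalues of real matrices. Cipolloni, Erdős and Xu [CEX] proved an essentially optimal upper bound on $|O_{ij}|/\sqrt{O_{ii}O_{jj}}$, and state the universality of $O_{ij}$ as an open conjecture. See [CXR] for replica calculations and numerical evidence.

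We prove both conjectures in the bulk, in the sense of convergence in law, and solve the depletion problem. We do not treat the spectral edge or convergence of moments.

### The limit

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms. A standard Gaussian matrix over $\mathbb F\in\{\mathbb R,\mathbb C\}$ has i.i.d. centred Gaussian entries with $\mathbb E|g|^2=1$, circularly symmetric if $\mathbb F=\mathbb C$.

The smallest singular values of a $K\times K$ standard Gaussian matrix, multiplied by $\sqrt K$, converge jointly in law to the hard-edge points $1/s_1<1/s_2<\cdots$ [RR]. Let $S_n=\operatorname{diag}(s_1,\dots,s_n)$. Let $\mathsf G_n$ be the $n\times n$ corner of an independent infinite standard Gaussian matrix over $\mathbb F$. Define
$$\xi(w)=\lim_{n}\det(1-wS_n\mathsf G_n),\qquad \mathcal A(w)=\lim_n\operatorname{adj}(1-wS_n\mathsf G_n)\,S_n .\tag{1.1}$$
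We show in Section 3 that the limits exist in probability, locally uniformly in $w$, the second in Hilbert–Schmidt norm on $\ell^2$. Thus $\mathcal A/\xi$ plays the role of the inverse of the pencil $S^{-1}-w\mathsf G$.

### Results

Fix $|z_0|<1$ and put $\mu=\sqrt{1-|z_0|^2}$. **Let $\mathbb F=\mathbb R$ if both $\chi$ and $z_0$ are real, and $\mathbb F=\mathbb C$ otherwise.** Throughout,
$$\zeta=w/\sqrt N,\qquad z=z_0+\zeta,\qquad Y(w)=X-z,\qquad R(w)=Y(w)^{-1}.$$
Define the entire functions
$$\xi_N(w)=e^{-\sqrt N\bar z_0w}\,\frac{\det Y(w)}{\det Y(0)},\qquad \mathcal A_N(w)=\xi_N(w)\frac{R(w)}{\mu N}.$$
On the event $\det Y(0)=0$, whose probability tends to zero, set $\xi_N=1$ and $\mathcal A_N=0$. Put
$$\mathcal T_{N,p}(w_1,\dots,w_{2p})=\operatorname{tr}\big[\mathcal A_N(w_1)\mathcal A_N(w_2)^*\cdots\mathcal A_N(w_{2p-1})\mathcal A_N(w_{2p})^*\big],$$
and define $\mathcal T_p$ from $\mathcal A$ in the same way.

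**Theorem 1 (local limit of the resolvent).** The family $(\xi_N,\mathcal T_{N,1},\mathcal T_{N,2},\dots)$ converges in law to $(\xi,\mathcal T_1,\mathcal T_2,\dots)$, in the topology of locally uniform convergence.

**Theorem 2 (universality of all overlaps).** The zeros $\hat w_1,\hat w_2,\dots$ of $\xi$ are almost surely simple. Put $\mathcal P_i=-\mathcal A(\hat w_i)/\xi'(\hat w_i)$. One can couple the matrices with $(\xi,\mathcal A)$ and label their eigenvalues so that almost surely, for all $i,j$,
$$\sqrt N(\lambda_i-z_0)\to\hat w_i,\qquad \frac{O_{ij}}{N(1-|z_0|^2)}\to\operatorname{tr}\mathcal P_i\mathcal P_j^* ,$$
and for each $L$ the labels of the eigenvalues within $L/\sqrt N$ of $z_0$ stay bounded. All longer alternating traces of the matrices $P_i/(\mu\sqrt N)$ and their adjoints converge as well.

If $\mathbb F=\mathbb C$, the points $(\hat w_i,\|\mathcal P_i\|_2^2)$ have intensity $\pi^{-1}s^{-3}e^{-1/s}\,d^2w\,ds$.

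The case of real $\chi$ and non-real $z_0$ proves the bulk conjecture of [WCF], for all entry distributions in our class.

Now let $\mathbb F=\mathbb R$. To a zero $x+iy$ with $y>0$ and projector $\mathcal P=rl^*$, attach the marks
$$s=\|\mathcal P\|_2^2,\quad a=\Big(1-\frac{|r^Tr|^2}{\|r\|^4}\Big)^{-1/2},\quad b=\Big(1-\frac{|l^Tl|^2}{\|l\|^4}\Big)^{-1/2},\quad \phi=\arg\operatorname{tr}\mathcal P\mathcal P^T .$$
Here $s$ is the scaled self-overlap. The scaled overlap with the conjugate eigenvalue is $s\sqrt{(1-a^{-2})(1-b^{-2})}\,e^{i\phi}$. Put $\kappa=\sqrt{(1-a^{-2})(1-b^{-2})}\cos\phi$.

**Theorem 3 (depletion regime).** With respect to $dx\,dy\,ds\,da\,db\,d\phi/2\pi$ on $\{y,s>0;\ a,b\ge1\}$, the marked zeros have intensity
$$\frac{4y^2a^4b^4}{\pi s^5}\exp\Big(-2y^2(a^2+b^2-2)-\frac{a^2b^2(1+\kappa)}{s}\Big)\int_0^1(1-u)e^{-4y^2u}\,\mathsf p(u)\,du,\tag{1.2}$$
where
$$\mathsf p(u)=1+8y^2s(1-u-u\kappa)+16y^4s^2(1-u/a^2)(1-u/b^2).$$
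Given $y$, the density of $s$ is asymptotic to $c(y)s^{-3}$ as $s\to\infty$, with $c(y)>0$. As $y\downarrow0$, the variable $4y^2s$ converges in law to the density $\frac2\pi v^{-1/2}(1+v)^{-2}$ on $v>0$.

So the intermediate tail exponent near the real axis is $5/2$. The simulations in [WCF] had suggested $2$.

### Method

We add a small Gaussian component and delete $K=N^\delta$ rows, in a basis where those rows are almost centred. The kernel of the remaining rows is a holomorphic family of $K$-dimensional subspaces. The main estimate, Proposition 4, shows that this family varies only on scales $|w|$ of order almost $\sqrt K$. For bounded $w$, the deleted rows restricted to the kernel therefore form a linear Gaussian pencil. The local law identifies its two scale parameters. Eigenvalue universality is not used.

A hard-edge determinant field for ratios of two independent matrices appears in [Vi]. In our problem the second matrix of the pencil is the identity, and the work lies in producing the Gaussian matrix $\mathsf G$ from it.

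## 2. Preliminaries

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. It is *likely* if it fails with probability $O(N^{-c})$ for some $c>0$. We write $V=O_\prec(V')$ if $|V|\le N^\varepsilon V'$ w.o.p. for every $\varepsilon>0$. Estimates at finitely many points $w_j$ are uniform in their positions within the stated range. $B^+$ is the Moore–Penrose inverse, and $P_E^\perp$ is the orthogonal projection onto $E^\perp$.

### Known inputs

Let $X$ have independent centred entries of variance $1/N$, with all moments of $\sqrt NX_{ab}$ bounded uniformly. The laws may depend on $N$. Let $|z|\le1-c$. Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $Y=X-z$, with left and right singular vectors $u_k,v_k$.

We have $\|X\|\le C$ w.o.p. The local law [BYY, AEK] states that for $N^{-1}\le\eta\le N^{10}$,
$$\sum_k\frac{\eta^2}{\sigma_k^2+\eta^2}=N\eta m+O_\prec(1),\qquad\text{where } m>0,\quad \frac1m=\eta+m+\frac{|z|^2}{\eta+m}.$$
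It also states that the diagonal entries of $\eta(YY^*+\eta^2)^{-1}$ and $\eta(Y^*Y+\eta^2)^{-1}$ are $O_\prec(1)$. Dyadic summation and integration in $\eta$ give the following standard consequences.

- **(L1)** For each $\varepsilon>0$, w.o.p. $ck/N\le\sigma_k\le Ck/N$ for all $k\ge N^\varepsilon$.
- **(L2)** For $N^{-1}\le\eta\le N^{-1/2}$, $\ \sum_k\eta^2/(\sigma_k^2+\eta^2)=N\eta\sqrt{1-|z|^2}+O_\prec(1)$.
- **(L3)** The entries of $Y^{-1}$ are $O_\prec(1+1/(N\sigma_1))$.
- **(L4)** Simultaneously in $z$, $\ \sum_k\log(\sigma_k^2+N^{-2})=N(|z|^2-1)+O_\prec(1)$. When $\sigma_1\ge N^{-2}$, the same holds for $\log|\det Y|^2$.

For real matrices at non-real $z_0$ we need one more input. It goes back to [CES]; a much stronger form is in [CEX].

- **(L5)** There is $\omega\in(0,1)$ with the following property. For real i.i.d. $X$, $|z|,|z'|\le1-c$ and $|z-z'|\ge c$, w.o.p. $|v_k(z)^*v_l(z')|\le N^{-\omega}$ for all $k,l\le N^\omega$.

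We also use two Gaussian facts.

- **(G1)** [Ve] Let $\Gamma$ be standard Gaussian with $n$ rows, and let $B$ be deterministic. With probability at least $1-Ce^{-n}$, $\|\Gamma B\|\le C(\|B\|_2+\sqrt n\|B\|)$. If $B$ is over the same field as $\Gamma$, then with the same probability $\big|\|x^*\Gamma B\|-\|B\|_2\big|\le C\sqrt n\|B\|$ for all unit $x$.
- **(G2)** [Sz] Let $s_1\ge s_2\ge\cdots$ be the singular values of $(\sqrt K\Gamma)^{-1}$, with $\Gamma$ standard $K\times K$ Gaussian. Then $\mathbb P(s_j>C_0/j)\le e^{-j^2}$.

### Two row-exposure lemmas

The first lemma is the argument of Sankar, Spielman and Teng [SST].

**Lemma 1.** Let $F=F_0+\Gamma Q$ be $n\times n$, where $\Gamma$ is real or complex standard Gaussian, $F_0$ and $Q$ are deterministic complex matrices, and $Q^*Q\ge1$. Then $\mathbb P(\|F^{-1}\|_2\ge x\sqrt n)\le C/x$.

*Proof.* For a real unit vector $e$ we have $\|F^{-1}e\|=1/|e^TF\nu|$, where $\nu$ is a unit vector killed by $(1-ee^T)F$. Given the latter matrix, $e^TF\nu$ is Gaussian with variance at least $1$. Hence $\mathbb P(\|F^{-1}e\|\ge x)\le C/x$.

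For an independent real standard Gaussian vector $g$, it follows that $\mathbb P(\|F^{-1}g\|\ge x\sqrt n)\le C/x$. Given $F$, the Paley–Zygmund inequality gives $\|F^{-1}g\|\ge\|F^{-1}\|_2/2$ with probability at least $c$. ∎

The point of the second lemma is that the test matrix may depend on the kernel.

**Lemma 2.** Let $B=B_0+\tau\Gamma$ be an $n\times(n+k)$ matrix over $\mathbb R$ or $\mathbb C$, with $k\ge1$, $B_0$ deterministic and $\Gamma$ standard Gaussian over that field. Let $J$ be a matrix over the same field with $n$ rows, at most $k$ columns and $\|J\|\le1$. It may be any measurable function of $\ker B$. Then
$$\mathbb P\big(\|B^+J\|>C/(\tau\sqrt k)\big)\le e^{-k}.$$

*Proof.* Fix a unit vector $e$ and condition on $(1-ee^*)B$. Its kernel $\mathcal K'$ has dimension $k+1$. The functional $\ell=e^*B|_{\mathcal K'}$ is a nondegenerate Gaussian, and its kernel is $\mathcal K=\ker B$. If $\nu$ is a unit vector in $\mathcal K'\ominus\mathcal K$, then $B^+e=\nu/\ell(\nu)$.

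Conditioning on $\mathcal K$ means conditioning on the line spanned by $\ell$. By polar coordinates, $\ell(\nu)$ then has the law of a Gaussian variable $\theta$ reweighted by $|\theta|^q$, where $q=k$ over $\mathbb R$ and $q=2k$ over $\mathbb C$. Here $\theta$ is $\ell(\nu)$ under the linear conditioning $\ell|_{\mathcal K}=0$, with $\mathcal K$ held fixed. Its variance is $v^2=\tau^2$.

By symmetry and convexity, $\mathbb E|\theta|^q\ge\mathbb E|\theta-\mathbb E\theta|^q\ge(cv\sqrt k)^q$. Therefore
$$\mathbb P\big(|\ell(\nu)|<v\sqrt k/x\ \big|\ (1-ee^*)B,\ \mathcal K\big)\le(C/x)^k.\tag{2.1}$$
So $\mathbb P(\|B^+e\|>x/(\tau\sqrt k)\mid\mathcal K)\le(C/x)^k$. For almost every $\mathcal K$ this holds for a countable dense set of $e$, and then for all $e$ by Fatou's lemma. Given $\mathcal K$, take a $1/2$-net with at most $25^k$ points on the unit sphere of the domain of $J$. A union bound with $x$ a large constant finishes the proof. ∎

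## 3. Gaussian pencils

Let $S=\operatorname{diag}(s_1,\dots,s_K)$ be as in (G2). Let $\mathsf V$ be Haar orthogonal or unitary, and let $\Gamma$ be standard $K\times N$ Gaussian. All three are over $\mathbb F$ and independent. For deterministic complex $N\times K$ matrices $\Phi(w)$, put
$$\Theta(w)=\sqrt K\,\Gamma\Phi(w)\mathsf V,\qquad \xi^\Phi=\det(1+S\Theta),\qquad \mathcal A^\Phi=\operatorname{adj}(1+S\Theta)\,S .$$

**Lemma 3.** The limits (1.1) exist. Moreover:

(a) If $\|\Phi(w)\|_2^2\le b$, then $\mathbb E\log(1+|\xi^\Phi(w)|^2+\|\mathcal A^\Phi(w)\|_2^2)\le C_b$.

(b) Let $K\to\infty$. Suppose that $\|\Phi(w_j)-w_jD\|_2\to0$ at finitely many points, where $D$ is over $\mathbb F$, $\|D\|_2\to1$ and $\|D\|\to0$. Then the values of $(\xi^\Phi,\mathcal A^\Phi)$ at these points converge jointly in law to those of $(\xi,\mathcal A)$.

*Proof.* We use orthogonality of minors, as in [BCG]. With $s_I=\prod_{i\in I}s_i$,
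$$\xi^\Phi=\sum_Is_I\det\Theta_{I,I},\qquad \mathcal A^\Phi_{ij}=\frac{\partial\xi^\Phi}{\partial\Theta_{ji}}=\sum_{I\ni i,j}\pm s_I\det\Theta_{I\setminus j,I\setminus i}.$$
Minors with different row sets are orthogonal in $L^2$, since changing the sign of a row preserves the law. For a $k\times k$ minor, the Cauchy–Binet formula, averaging over $\mathsf V$, and Maclaurin's inequality give
$$\mathbb E|\det\Theta_{I,I'}|^2=k!\,K^ke_k(\Phi^*\Phi)\Big/\binom Kk\le k!\,b^k .$$
Here $e_k$ is the elementary symmetric function of the eigenvalues. Assume $b\ge1$ and set
$$\Psi(x)=\sum_Is_I^2\,|I|!\,x^{|I|}=\int_0^\infty e^{-u}\prod_j(1+uxs_j^2)\,du .$$
Since $k!b^k+k^2(k-1)!b^{k-1}\le k!(2b)^k$, we get
$$\mathbb E\big(|\xi^\Phi|^2+\|\mathcal A^\Phi\|_2^2\mid S\big)\le\Psi(2b).$$
Replacing $S$ and $\Theta$ by their $n\times n$ corners removes the terms $I\not\subset\{1,\dots,n\}$. The conditional mean square error is at most
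$$2b\,\Psi(4b)\sum_{j>n}s_j^2.\tag{3.1}$$

Let $j_0$ be the last index with $s_j>C_0/j$, or $0$ if there is none. By (G2), $j_0$ has Gaussian tails. By Lemma 1, $\mathbb P(s_1>x)\le C/x$. The product in $\Psi$ is at most $(1+xs_1^2)^{j_0}(1+u)^{j_0}e^{C\sqrt{ux}}$, so $\mathbb E\log\Psi(x)\le C_x$. Jensen's inequality gives (a). It also follows that (3.1) tends to zero in probability as $n\to\infty$, uniformly in $K$.

The same bounds hold for the limiting sequence $(s_j)$ and $\Theta=-w\mathsf G_n$, with $b=\max(1,|w|^2)$. Together with Cauchy's formula, they give the limits (1.1).

For (b), let $\mathsf V_n$ consist of the first $n$ columns of $\mathsf V$. The hypotheses give $K\mathsf V_n^*D^*D\mathsf V_n\to1$ in probability. So the $n\times n$ corners of the $\Theta(w_j)$ converge jointly in law to $-w_j\mathsf G_n$, independently of $S$. Now use (3.1). ∎

## 4. The kernel moves slowly

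Set
$$\delta=\omega/1000,\quad K=\lfloor N^\delta\rfloor,\quad t=K^{-1/1000},\quad \Lambda=t^{-2},\quad \tau=\sqrt{t/N}.$$
Let $\beta$ be Bernoulli with mean $(1-t)^3$. Let $g$ be standard Gaussian, real if $\chi$ is real and complex otherwise, with $\beta,g,\chi$ independent. The variable
$$\chi'=\frac{\beta\chi}{1-t}+\sqrt t\,g$$
has the same mixed moments as $\chi$ up to order three. Its fourth moments differ by $O(t)$.

**In Sections 4 and 5, $X$ has entries $\chi'/\sqrt N$.** Thus $X=A+\tau G$, where $G$ is standard Gaussian and $A/\sqrt{1-t}$ is an independent i.i.d. matrix.

Let $E_k$ be the span of the first $k$ left singular vectors of $A-z_0$. By (L1), w.o.p.
$$\|A\|\le C,\qquad \|P_{E_k}(A-z_0)\|\le Ck/N\quad(K\le k\le N).\tag{4.1}$$
Choose an $N\times K$ isometry $U$, depending only on $A$, as follows.

- **Case I:** $G$ is over $\mathbb F$. Take $U$ over $\mathbb F$ with range $E_K$.
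- **Case II:** $G$ is real and $z_0\notin\mathbb R$. Take $\operatorname{Ran}U\subset E_{2K}$ with $U^TU=0$.

The second choice is possible because a complex symmetric bilinear form in dimension $2K$ has an isotropic subspace of dimension $K$. In Case II put $E=\operatorname{Ran}U\oplus\operatorname{Ran}\bar U$. Then $\Gamma_1=U^*G$ is standard *complex* Gaussian and independent of $P_E^\perp G$, and
$$G=U\Gamma_1+\bar U\bar\Gamma_1+P_E^\perp G.\tag{4.2}$$

Let $B(w)=(1-UU^*)Y(w)$ and $H=B(0)^+$. Let $Q_0$ be an $N\times K$ isometry over $\mathbb F$ onto $\ker B(0)$. Put
$$Q(w)=(1-\zeta H)^{-1}Q_0,\qquad H(w)=(1-\zeta H)^{-1}H,\qquad \Phi(w)=Q(w)-Q_0 .$$
Since $B(w)=B(0)(1-\zeta H)$ and $Q_0^*H=0$, we have
$$B(w)Q(w)=0,\quad B(w)H(w)=1-UU^*,\quad Q_0^*\Phi(w)=0,\quad Q_0^*H(w)=0.\tag{4.3}$$

**Proposition 4.** W.o.p., for all complex $|w|\le r_*:=\sqrt K/\Lambda$, the matrix $1-\zeta H$ is invertible and
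$$\|Q(w)\|\le2,\qquad\|H(w)\|\le\Lambda N/K,\qquad\|H(w)\|_2\le\Lambda N/\sqrt K .$$

*Proof.* Condition on an $A$ satisfying (4.1). Split the identity matrix into $\lceil N/K\rceil$ blocks $J$ of at most $K$ columns. Both bounds on $H(w)$ follow if, for each block,
$$\|H(w)J\|\le Ct^{-1}\sqrt{N/K}.\tag{4.4}$$

**Case I.** We use the scales $K,2K,4K,\dots$ below $N$, together with $N$. For a scale $k$, let $B_k=P_{E_k}^\perp Y(0)$ and let $\Pi_k$ project onto its kernel. Put $H_k=B_k^+=(1-\Pi_k)R(0)$. The projections increase with $k$, and $(1-\Pi_k)H=H_k$.

We claim that for scales $k\le m$ with $k<N$, w.o.p.
$$\|H_kJ\|\le Ct^{-1}\sqrt{N/k}\tag{4.5}$$
for any given contraction $J$ over $\mathbb F$ that has at most $k$ columns and depends only on $\Pi_m$.

For $m=k$ or $m=N$ this follows from Lemma 2. Otherwise, Lemma 2 first gives $\|H_mJ\|\le C/(\tau\sqrt m)$. Let $Y'$ and $J'$ be the rows of $Y(0)$ and $J$ in $E_m\ominus E_k$. The matrix $Y'$ is independent of $B_m$. By (G1) and (4.1),
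$$\|J'-Y'H_mJ\|\le1+C(\tau\sqrt m+m/N)\|H_mJ\|\le Ct^{-1/2}.$$
A solution of $B_kZ=P_{E_k}^\perp J$ is
$$Z=H_mJ+(Y'\Pi_m)^+(J'-Y'H_mJ),$$
so $\|H_kJ\|\le\|Z\|$. Given $B_m$ and $Y'(1-\Pi_m)$, the last factor is fixed, and $Y'|_{\ker B_m}$ is an $(m-k)\times m$ matrix as in Lemma 2. That lemma proves (4.5).

Split an orthonormal basis of $\operatorname{Ran}\Pi_m$ into blocks of at most $k$ vectors. Then (4.5) gives
$$\|H_k\Pi_m\|\le Ct^{-1}\sqrt{Nm}/k\qquad(k\le m).\tag{4.6}$$
Introduce the norm
$$\|x\|_*=\max\Big(\sqrt K\|x\|,\ \max_k\sqrt k\,\|(1-\Pi_k)x\|\Big).$$
Write $x=\Pi_kx+\sum_{m>k}(\Pi_m-\Pi_{m^-})x$, where $m^-\ge m/2$ is the preceding scale. By (4.6),
$$\sqrt k\,\|H_kx\|\le Ct^{-1}\sqrt N\Big(\|x\|+\sum_{m>k}\frac{\|x\|_*}{\sqrt k}\Big)\le Ct^{-1}\sqrt{N/K}\,(\log N)\|x\|_* .$$
So for $|w|\le r_*$, the operator $\zeta H$ has $*$-norm at most $Ct\log N\le1/2$, and the Neumann series converges. We have $\|Q_0x\|_*=\sqrt K\|x\|$. For a coordinate block, (4.5) gives $\|HJx\|_*\le Ct^{-1}\sqrt N\|x\|$. Hence $\|Q(w)\|\le2$ and (4.4) holds.

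**Case II.** Fix $|w|\le r_*$. Write $B=B(w)$, $\mathcal K=\ker B$ and $\mathcal V=\mathcal K+\bar{\mathcal K}$. We first show that for each unit $e\perp\operatorname{Ran}U$,
$$\mathbb P\big(\|P_{\mathcal V}^\perp B^+e\|>x/(\tau\sqrt K)\ \big|\ \mathcal K\big)\le(C/x)^K.\tag{4.7}$$
By linearity it suffices to treat $e\in\operatorname{Ran}\bar U$ and real $e\perp E$. In the first case, (4.2) shows that $e^*B$ has standard complex noise, independent of the other rows of $B$. So the proof of Lemma 2 applies unchanged.

For real $e\perp E$, the noise in $e^*B$ is real. The functional $\ell$ in that proof is still nondegenerate, provided that $\mathcal K'$ contains no nonzero real vector. A real $x\in\mathcal K'$ satisfies $(X-z)x\in E':=E+\mathbb Ce$. Taking imaginary parts gives $x\in E'$, and then $Xx\in E'$. But $P_{E'}^\perp X|_{E'}$ is almost surely injective, so $x=0$.

The constraint $\ell|_{\mathcal K}=0$ fixes the real noise exactly on $\mathcal V$. So (2.1) holds with $v=\tau\|P_{\mathcal V}^\perp\nu\|$. This proves (4.7).

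Next we remove the projection. Lemma 2, applied to the transpose, shows that $P_E^\perp X|_E$ has least singular value at least $c\sqrt t$ w.o.p. For $y\in\mathcal K$ we have $P_E^\perp(X-z)y=0$, and therefore $\|y\|\le Ct^{-1/2}\|P_E^\perp y\|$.

Write $B^+e=p+y_1+\bar y_2$ with $p\perp\mathcal V$ and $y_1,y_2\in\mathcal K$. Then
$$P_E^\perp e=P_E^\perp(X-z)p+(\bar z-z)P_E^\perp\bar y_2 .$$
Since $B^+e\perp\mathcal K$ and $|\operatorname{Im}z|\ge c$, we get
$$\|B^+e\|\le\|p+\bar y_2\|\le Ct^{-1/2}(\|p\|+1).$$
With (4.7) and a net, this gives w.o.p.
$$\|B(w)^+J\|\le Ct^{-1}\sqrt{N/K}\tag{4.8}$$
for the coordinate blocks, and also for $J=\Pi(w)$, the projection onto $\ker B(w)$. In particular $\|B(w)^+\|\le N^2$. So (4.8) extends from an $N^{-10}$-net to the whole disc.

We have $d\Pi=B^+\Pi\,d\zeta+(B^+\Pi\,d\zeta)^*$. Hence $\|\Pi(w)-\Pi(0)\|\le Ct\le1/2$ on the disc. A null vector of $1-\zeta H$ would lie in $\ker B(w)$ and be orthogonal to $\ker B(0)$, so there is none. Now (4.3) gives $\|Q(w)\|\le2$ and $H(w)=(1-Q(w)Q_0^*)B(w)^+$. This proves (4.4). ∎

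Put $D=\Phi'(0)=HQ_0/\sqrt N$, a matrix over $\mathbb F$. On the event of Proposition 4, Cauchy's estimates give, for $|w|\le r_*/2$,
$$\|D\|\le\frac{C\Lambda}{\sqrt K},\qquad\|\Phi(w)-wD\|\le\frac{C\Lambda^2|w|^2}{K},\qquad\|H(w)-H\|\le\frac{C\Lambda^2N|w|}{K^{3/2}}.\tag{4.9}$$
The corresponding Hilbert–Schmidt bounds hold with an extra factor $\sqrt K$.

## 5. Reduction to a Gaussian pencil

### Making the deleted rows centred and independent

**Lemma 5.** Fix $p$ and points $|w_1|,\dots,|w_p|\le K$. On an enlarged probability space there are matrices $\hat X$ and $\Gamma$ with these properties:

- $(A,\hat X)$ has the law of $(A,X)$;
- $\Gamma$ is standard $K\times N$ Gaussian over $\mathbb F$, independent of $(A,\hat X)$;
- for $\tilde Y(w)=(1-UU^*)(\hat X-z)+\tau U\Gamma$, it is likely that for all $j$,
$$\frac{\det\tilde Y(w_j)}{\det Y(w_j)}=1+O(K^{-1}),\qquad\|\tilde Y(w_j)^{-1}-R(w_j)\|_2\le N/K .$$

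*Proof.* We first need delocalization in directions that depend on $A$. Let $Y=Y(w_j)$, and let $q$ be a unit vector independent of $G$ given $A$. We claim that w.o.p.
$$\sum_{i\le k}|u_i^*q|^2\le\frac{Ck}{Nt}\qquad(K\le k\le N).\tag{5.1}$$
We may assume that $q$ is real if $G$ is. Let $\mathcal W$ be the span of the lowest $k$ right singular vectors of $(1-qq^*)Y$. That matrix has norm at most $\sigma_k$ on $\mathcal W$. The independent row $q^*Y$ has norm at least $c\tau\sqrt k$ on $\mathcal W$, w.o.p.

So some unit $x$ satisfies $Yx=\theta q+e$ with $|\theta|\ge c\tau\sqrt k$ and $\|e\|\le\sigma_k$. Projecting onto the span of $u_1,\dots,u_k$ bounds the left side of (5.1) by $4\sigma_k^2/|\theta|^2$. Now use (L1). By transposition, (5.1) also holds for the $v_i$.

By Lemma 1, it is likely that $\sigma_1\ge1/(NK)$. Dyadic summation then gives $\sum_i|u_i^*q|^2/\sigma_i\le K^3$, the same for the $v_i$, and $\sum_i1/\sigma_i\le NK^3$. For $q,q'$ as above, Cauchy–Schwarz yields
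$$|q'^*Rq|\le K^3,\qquad \|Rq\|\le\sum_i\frac{|u_i^*q|}{\sigma_i}\le K^3\sqrt N,\qquad\|q^*R\|\le K^3\sqrt N.\tag{5.2}$$

Let $\mathbf U=U$ in Case I and $\mathbf U=(U,\bar U)$ in Case II. We will arrange that $\tilde Y-Y=\mathbf U\Delta$. Then
$$\frac{\det\tilde Y}{\det Y}=\det(1+\Delta R\mathbf U),\qquad \tilde Y^{-1}=R-R\mathbf U(1+\Delta R\mathbf U)^{-1}\Delta R .$$
Write $M(R)=(R/\sqrt N,\ R\mathbf U)$. By (5.2), it suffices that $\|\Delta M(R)\|_2\le K^{-10}$ be likely.

In Case I take $\hat X=X$ and $\Gamma=U^*G$. Then $\Delta=-U^*(A-z)$ has rows of norm at most $2K/\sqrt N$. So (5.2) gives $\|\Delta M(R)\|_2\le K^6/\sqrt N$, which suffices.

In Case II let $\Gamma_2,\Gamma_3$ be independent copies of $\Gamma_1$. Obtain $X^\circ$, $Y^\circ$ and $R^\circ$ by replacing $\Gamma_1$ with $\Gamma_3$ in (4.2). Then
$$R=R^\circ+R^\circ\mathbf U\,\mathbf U^*(Y^\circ R-1).$$
The rows of $\mathbf U^*Y^\circ$ are independent of $G$ given $A$, and have bounded norm w.o.p. By (5.2), it is therefore likely that for every $\Delta$,
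$$\|\Delta M(R)\|_2\le 2K^5\|\Delta M(R^\circ)\|_2.\tag{5.3}$$

Let $\mathsf M=N^{-1/2}\big(M(R^\circ(w_1)),\dots,M(R^\circ(w_p))\big)$. In each expansion $R^\circ=\sum_iv_iu_i^*/\sigma_i$, keep only the terms $i\le N^\omega$, and call the result $\mathsf M_0$. By (L1) and (5.1), $\|\mathsf M-\mathsf M_0\|_2^2\le K^2N^{-\omega}$ w.o.p.

By (5.2), it is likely that $\mathsf M_0=\sum_{i,j}v_i(w_j)m_{ij}^*$ with $\sum\|m_{ij}\|\le CK^4$. Since $X^\circ$ is real, $\overline{v_i(z)}$ is a singular vector at $\bar z$. Thus (L5) gives $\|\mathsf M_0^T\mathsf M_0\|_1\le CK^8N^{-\omega}$.

Put $\rho=\mathsf M_0\mathsf M_0^*$, and let $\mathsf E$ be the positive spectral projection of $\rho-\bar\rho$. The Powers–Størmer inequality [PS], $\|\rho^{1/2}-\bar\rho^{1/2}\|_2^2\le\|\rho-\bar\rho\|_1$, gives
$$\|(1-\mathsf E)\mathsf M_0\|_2^2+\|\bar{\mathsf E}\mathsf M_0\|_2^2=\operatorname{tr}\rho-\tfrac12\|\rho-\bar\rho\|_1\le\operatorname{tr}\rho^{1/2}\bar\rho^{1/2}\le\|\mathsf M_0^T\mathsf M_0\|_1.\tag{5.4}$$
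Define
$$\Gamma=\Gamma_1\mathsf E+\Gamma_2(1-\mathsf E),\qquad\hat\Gamma=\Gamma_2\mathsf E+\Gamma_1(1-\mathsf E).$$
Given $(A,X^\circ)$, these are independent standard complex Gaussian matrices. Obtain $\hat X$ by replacing $\Gamma_1$ with $\hat\Gamma$ in (4.2). The distributional claims follow, and
$$\tilde Y-Y=-UU^*(A-z)+\tau U(\Gamma_2-\Gamma_1)(1-\mathsf E)+\tau\bar U\,\overline{(\Gamma_2-\Gamma_1)}\,\bar{\mathsf E}.$$
The first term is bounded as in Case I. Write the other two as $\mathbf U\Delta'$. By (5.4), on a likely event the conditional mean of $N\|\Delta'\mathsf M\|_2^2$ given $(A,X^\circ)$ is at most $CK^9N^{-\omega}\le K^{-900}$. Markov's inequality and (5.3) finish the proof. ∎

From now on $H,Q,\Phi,D$ are built from $\hat X$, and $0$ is one of the points $w_j$. For $|w|\le r_*$,
$$\frac{\det\tilde Y(w)}{\det\tilde Y(0)}=\det(1-\zeta H)\,\frac{\det\Gamma Q(w)}{\det\Gamma Q_0},\tag{5.5}$$
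$$\tilde Y(w)^{-1}=H(w)+Q(w)\big(\Gamma Q(w)\big)^{-1}\big(\tau^{-1}U^*-\Gamma H(w)\big).\tag{5.6}$$
Indeed, $\tilde Y(w)(1-\zeta H)^{-1}$ is block triangular. Its diagonal blocks are $\tau\Gamma Q(w)$ and the restriction of $B(0)$ to $(\ker B(0))^\perp$, which gives (5.5). Formula (5.6) follows from (4.3).

### The first scale parameter

**Lemma 6.** It is likely that $\|D\|_2=1+O(N^{-c})$, and that $\det(1-\zeta H)=e^{\sqrt N\bar z_0w}(1+O(N^{-c}))$ on any fixed compact set.

*Proof.* Let $\hat Q$ be any complex $N\times K$ isometry. Revealing the rows of $\Gamma$ one at a time gives $|\det\Gamma\hat Q|^2=\prod_{j=1}^K\|g_j\Pi_j\|^2$, where $\Pi_j$ is a projection of rank $j$ determined by the rows already revealed.

Conditionally, the $j$th factor has mean $j$ and variance at most $2j$. It stochastically dominates half a chi-square variable with $j$ degrees of freedom. So $\log(\|g_j\Pi_j\|^2/j)$ has conditional mean and second moment $O(1/j)$. Since $Q^*Q=1+\Phi^*\Phi$, it follows that
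$$\log|\det\Gamma Q(w)|^2-\log K!-\log\det(1+\Phi(w)^*\Phi(w))$$
is $O(\log K)$ in $L^2$, conditionally on $(A,\hat X)$.

Let $\varrho=K^{1/10}$. For $|w|=\varrho$, (4.9) gives $\log\det(1+\Phi^*\Phi)=\|D\|_2^2\varrho^2+O(1)$. Put
$$h(w)=\log\det(1-\zeta H)-\sqrt N\bar z_0w=\sum_{l\ge1}h_lw^l .$$
The spectral radius of $H/\sqrt N$ is at most $1/r_*$, so $|h_l|\le Nr_*^{-l}$ for $l\ge2$. With $d=\lceil10/\delta\rceil$, the terms $l>d$ sum to $O(N^{-1})$ on $|w|\le\varrho$.

Apply Lemma 5 at $0$ and at the $2d+1$ points $w_j=\varrho e^{2\pi ij/(2d+1)}$. Compare (5.5) with (L4), using
$$N(|z|^2-|z_0|^2)=2\sqrt N\operatorname{Re}\bar z_0w+|w|^2.$$
We find that it is likely that, for all $j$,
$$(\|D\|_2^2-1)\varrho^2+2\operatorname{Re}\sum_{l=1}^dh_lw_j^l=O(\varrho^{1/2}).$$
Discrete Fourier inversion gives $\|D\|_2^2-1=O(\varrho^{-3/2})$ and $h_l=O(\varrho^{1/2-l})$ for $l\le d$. These conclusions concern only $(A,\hat X)$, so they do not depend on the coupling used. ∎

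### The left factor and the second scale parameter

Put $\mathcal S(w)=(\sqrt K\,\Gamma Q(w))^{-1}$.

**Lemma 7.** Let the points $w_j$ lie in a fixed compact set. There is a random $K\times N$ matrix $W$ with $WW^*=1$ such that it is likely that, for all $j$,
$$\big\|R(w_j)/(\mu N)-Q_0\mathcal S(w_j)W\big\|_2\le N^{-c}.$$

*Proof.* Let $w$ be one of the points. By Lemma 1, it is likely that $\|\mathcal S(w)\|_2\le\Lambda$. Put
$$L=\sqrt K\,\Gamma H/N,\qquad\alpha=\sqrt K\|H\|_2/N\le\Lambda.$$
By (G1), Proposition 4 and (4.9), w.o.p.
$$\|L\|+\|\Gamma\Phi(w)\|\le C\Lambda,\qquad\sqrt K\,\|\Gamma(H(w)-H)\|/N\le C\Lambda^2K^{-1/2}.$$
So (5.6) and Lemma 5 give
$$\|R(w)/N+Q_0\mathcal S(w)L\|_2\le C\Lambda^3K^{-1/2}.$$

Let $n=\lfloor K^{3/4}\rfloor$. Let $\Pi'$ project onto the right singular vectors of $\mathcal S(0)$ belonging to its $n$ largest singular values. We have
$$\mathcal S(w)=\mathcal S(0)-\mathcal S(w)\sqrt K\,\Gamma\Phi(w)\mathcal S(0).$$
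By (G2), therefore,
$$\|\mathcal S(w)(1-\Pi')\|_2\le Cn^{-1/2}+C\Lambda^2\sqrt K/n\le C\Lambda^2K^{-1/4}.$$

Given $(A,\hat X)$, the matrices $L$ and $\Gamma Q_0$ are independent. By (G1), w.o.p. the $n$ nonzero singular values of $\Pi'L$ lie within $C\Lambda\sqrt{n/K}$ of $\alpha$. Extend the polar factor of $-\Pi'L$ to a matrix $W$ with $WW^*=1$. Then $\|\Pi'(L+\alpha W)\|\le C\Lambda K^{-1/8}$. Combining these bounds,
$$\|R(w)/N-\alpha Q_0\mathcal S(w)W\|_2\le K^{-1/10}.\tag{5.7}$$

It remains to identify $\alpha$. The function $\mathcal N(Z)=(\operatorname{tr}[Z^*Z(1+Z^*Z)^{-1}])^{1/2}$ is $1$-Lipschitz in Hilbert–Schmidt norm, by Mirsky's inequality. Take $\varrho=K^{1/10}$. By (L2) and (5.7) at $w=0$,
$$\mathcal N(\varrho\alpha\,\mathcal S(0))=\sqrt{\varrho\mu}+O(1).$$
Now apply (L2) to the $K\times K$ Gaussian matrix $\Gamma Q_0/\sqrt K$ at $z=0$. For $x=\varrho\mu(1\pm\varrho^{-1/4})$ it gives $\mathcal N(x\mathcal S(0))=\sqrt x+O(1)$ w.o.p. By monotonicity, $|\alpha/\mu-1|\le\varrho^{-1/4}$. Substitute this in (5.7). ∎

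### Conclusion for the Gaussian-divisible matrix

Write $\sqrt K\,\Gamma Q_0=\mathsf US^{-1}\mathsf V^*$, with $\mathsf V$ Haar and independent of $S$. Condition on $(A,\hat X)$. Since $Q_0^*\Phi=0$, the process $\mathsf V^*\mathcal S(w)\mathsf U$ has the law of $(S^{-1}+\Theta(w))^{-1}$ from Section 3.

By (5.5) and Lemmas 5–7, at finitely many bounded points it is likely that
$$\xi_N=\xi^\Phi\,(1+O(N^{-c})),\qquad\big\|\mathcal A_N-Q_0\mathsf V\mathcal A^\Phi\mathsf U^*W\big\|_2\le N^{-c}\big(|\xi^\Phi|+\|\mathcal A^\Phi\|_2\big).$$
The isometric factors cancel in alternating traces. Lemma 6 and (4.9) verify the hypotheses of Lemma 3.

Put $\mathcal M_N=1+|\xi_N|^2+\|\mathcal A_N\|_2^2$. We have proved the following three statements for entries $\chi'$. The last uses Lemmas 1 and 7.

1. The finite-dimensional distributions in Theorem 1 converge.
2. For some $c>0$, $\mathbb E\min(\log\mathcal M_N(w),N^c)\le C$, uniformly on each compact set.
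3. For each $\varepsilon>0$, it is likely that $\|R(w)\|_2\le N^{1+\varepsilon}$, uniformly on each compact set.

## 6. Proofs of Theorems 1 and 2

### Removing the Gaussian component

We use Lindeberg replacement, as in [TV]. Let $X$ again be the original matrix, and let $X'$ be the matrix of Sections 4–5.

Fix points $w_1=0,w_2,\dots,w_p$ in a compact set. Fix a smooth nonincreasing function $\vartheta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let
$$\Upsilon(X)=f(X)\prod_j\vartheta\big(N^{-2-2\varepsilon}\|R(w_j)\|_2^2\big),$$
with $\Upsilon=0$ if some $Y(w_j)$ is singular. Here $f$ is one of the following:

- the constant $1$;
- a $C_c^\infty$ function of the $\xi_N(w_j)$ and finitely many alternating traces at these points;
- $\vartheta(\log\mathcal M_N(w_2)-u)$, with $u\in\mathbb R$.

We claim that for small $\varepsilon$, uniformly in the points and in $u$,
$$|\mathbb E\Upsilon(X)-\mathbb E\Upsilon(X')|\le N^{C\varepsilon}t,\tag{6.1}$$
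where $C$ does not depend on $\varepsilon$.

Replace the entries one at a time. At each step both matrices have the form $X^0+xe_ae_b^T$, with $x$ independent of $X^0$ and $|x|\le N^{-1/4}$ w.o.p. Let $\mathcal E$ be the event that the resolvents of $X^0$ at all $p$ points exist and have entries bounded by $N^{3\varepsilon}$.

If $\Upsilon\ne0$ for either matrix, then (L3) bounds its resolvent entries by $N^{2\varepsilon}$, w.o.p. The rank-one inversion formula then implies $\mathcal E$. So the complement of $\mathcal E$ contributes $O(N^{-D})$ for every $D$.

On $\mathcal E$, for $|x|\le N^{-1/4}$, the rank-one formulas show that the resolvent entries and $\log\xi_N(w_j)$ have derivatives in $(x,\bar x)$ of orders one to five bounded by $N^{C\varepsilon}$. Alternating traces of the matrices $R/N$ are averages of products of resolvent entries. So the derivatives of $\Upsilon$ obey the same bound.

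Taylor expansion and moment matching now give an error $N^{C\varepsilon}(tN^{-2}+N^{-5/2})$ per step. Summing over the $N^2$ steps proves (6.1).

Choose $\varepsilon$ so that $N^{C\varepsilon}t\le N^{-c}$. Taking $f=1$ and using statement 3 shows that the cutoff can be removed for both matrices at a cost $O(N^{-c})$. It also shows that $\sigma_1(Y(0))\ge N^{-2}$ is likely for $X$.

The second choice of $f$ transfers statement 1 to $X$. The third gives
$$\mathbb P_X(\log\mathcal M_N(w)>u+1)\le\mathbb P_{X'}(\log\mathcal M_N(w)>u)+CN^{-c}.$$
Integrating over $0\le u\le N^{c'}$, with $c'>0$ small, transfers statement 2.

### Tightness

Both $|\det Y|$ and $N^{-3/2}\|\operatorname{adj}Y\|_2$ are at most $\prod_k(\sigma_k^2+N^{-2})^{1/2}$. So for fixed $L$, (L4) gives $\sup_{|w|\le2L}\log\mathcal M_N(w)\le N^{c'}$ with probability tending to one. By statement 2, the average of $\log\mathcal M_N$ over the circle $|w|=2L$ is therefore tight.

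The function $\log\mathcal M_N$ is nonnegative and subharmonic, so its supremum on $|w|\le L$ is at most three times that average. The functions $\mathcal T_{N,p}$ are holomorphic or antiholomorphic in each variable, and are bounded by products of Hilbert–Schmidt norms. Montel's theorem gives tightness. This proves Theorem 1. ∎

### Eigenvalues and overlaps

Apply Theorem 1 to the Gaussian matrix over $\mathbb F$, with $z_0=0$. Since $\xi(0)=1$, Hurwitz's theorem identifies the zeros of $\xi$ with the real or complex Ginibre bulk process. This is a simple point process [BS].

For general $X$, use Skorokhod's representation to make the convergence in Theorem 1 almost sure. Hurwitz's theorem gives the labelling. At a simple zero $w=\sqrt N(\lambda_i-z_0)$,
$$\frac{P_i}{\mu\sqrt N}=-\frac{\mathcal A_N(w)}{\xi_N'(w)}.$$
Each alternating trace of these matrices is a value of $\mathcal T_{N,p}$ divided by values of $\xi_N'$ and their conjugates. So it converges as claimed.

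For the Gaussian ensembles, the eigenvalue counts in bounded discs converge in law and their means converge to the limiting means. They are thus uniformly integrable, and the marked intensities converge as well. For $\mathbb F=\mathbb C$, the limiting intensity $\pi^{-1}s^{-3}e^{-1/s}$ is given in [BD, F]. This proves Theorem 2. ∎

## 7. Proof of Theorem 3

By the last paragraph, it suffices to find the limiting marked intensity for a standard real Gaussian matrix of size $n+2$. Its eigenvalues are the points $w$ themselves. Let $w=x+iy$ range over a compact subset of the upper half-plane. By [E], the unmarked intensity tends to
$$\rho(y)=\sqrt{2/\pi}\,y\,e^{2y^2}\operatorname{erfc}(\sqrt2y).$$

### Change of variables

Edelman's decomposition ([E]; see [WCF, Section 3.1]) conjugates the matrix orthogonally to $\begin{pmatrix}T&W\\0&G\end{pmatrix}$. Here $T$ is $2\times2$ with eigenvalues $w,\bar w$, its right eigenvector has mark $a$, and
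$$\|T\|_2^2=2|w|^2+4y^2(a^2-1).\tag{7.1}$$
The intensity is proportional to
$$y^2|\det(G-w)|^2e^{-(\|T\|_2^2+\|W\|_2^2+\|G\|_2^2)/2}\,dx\,dy\,da\,dW\,dG.$$

Define $Z$ by $W=TZ-ZG$. The Jacobian is $|\det(G-w)|^2$. The nonzero rows of the spectral projector at $w$ are $P_T(1,Z)$, where $P_T$ is the projector of $T$.

By orthogonal invariance we may take $Z=\sqrt n\,(M^{-1},0)$ with $M\in GL_2(\mathbb R)$. Then $dZ$ becomes a constant times $|\det M|^{-n}d_HM$, where $d_HM$ is Haar measure. Put
$$T'=MTM^{-1},\qquad\mathsf C=MM^T(n+MM^T)^{-1}.$$
Complete the square in the first two rows of $G$. Up to a constant depending only on $n$, the intensity with respect to $dx\,dy\,da\,d_HM$ is
$$y^2e^{-\|T\|_2^2/2}\det(1+MM^T/n)^{-n/2}\,e^{-\frac12\operatorname{tr}T'^T(1-\mathsf C)T'}\;\mathbb E|\det F|^4.\tag{7.2}$$
Here, with $G$ standard real Gaussian,
$$F=\operatorname{diag}\big((1-\mathsf C)T',0\big)-w+\operatorname{diag}(\mathsf C^{1/2},1)\,G.$$

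For fixed $(T,M)$, the scaled projector converges, up to real isometries, to $\mathcal P=P_TM^{-1}=rl^*$. We have $M^{-1}=\mathcal P+\bar{\mathcal P}$, and $l^*$ is a left eigenvector of $T'$. Since $|\det(r,\bar r)|=\|r\|^2/a$, and likewise for $l$, we obtain
$$|\det M|=\frac{ab}s,\qquad\|M\|_2^2=\frac{2a^2b^2(1+\kappa)}s,\qquad\|T'\|_2^2=2|w|^2+4y^2(b^2-1).\tag{7.3}$$

For fixed $r$, the matrix $M^{-1}$ is a real linear function of $l\in\mathbb C^2$, and $d_HM\propto b^2\|l\|^{-4}dl$. For $l$ uniform on a sphere, $1/b$ is uniform on $[0,1]$, and $\arg l^Tl$ is independent and uniform. So $d_HM$ becomes a constant times $s^{-1}ds\,db\,d\phi$.

### The determinant

We use the standard Grassmann duality. Let $\Xi$ be an antisymmetric $4\times4$ matrix with independent standard complex Gaussian entries above the diagonal. For $n\times n$ matrices $N_1,\dots,N_4$ with direct sum $\mathbf N$, and real $\mathbf C\ge0$,
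$$\mathbb E\prod_{i=1}^4\det(N_i+\mathbf C^{1/2}G)=\mathbb E\operatorname{Pf}\begin{pmatrix}\Xi\otimes\mathbf C&\mathbf N\\-\mathbf N^T&\Xi^*\otimes1\end{pmatrix}.$$
To check this, write both sides as Grassmann integrals. Averaging over $G$ on the left, or over $\Xi$ on the right, produces the same factor $\exp(-\sum_{i<j}(\bar\psi_i^T\mathbf C\bar\psi_j)(\psi_i^T\psi_j))$.

Apply this to $F,F,\bar F,\bar F$, and write $(w_1,\dots,w_4)=(w,w,\bar w,\bar w)$. The Pfaffian factorizes. Each of the last $n-2$ coordinates contributes
$$|\operatorname{Pf}\Xi|^2+\sum_{i<j}|\Xi_{ij}|^2\prod_{k\ne i,j}w_k+|w|^4.\tag{7.4}$$
The first two coordinates contribute a fixed polynomial in the entries of $\Xi/\sqrt n$, $n\mathsf C$, $(1-\mathsf C)T'$, $w$ and their conjugates.

Let $q_1,q_2$ be the doubly degenerate singular values of $\Xi$. Then $|\operatorname{Pf}\Xi|=q_1q_2$, and the Gaussian weight is $e^{-q_1^2-q_2^2}$. The modulus of (7.4) is at most $(q_1^2+|w|^2)(q_2^2+|w|^2)$.

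Divide by $\mathbb E|\operatorname{Pf}\Xi|^{2n-4}$. Laplace's method localizes the integral at $q_1^2,q_2^2\sim n$. Thus $\Xi/\sqrt n$ becomes an antisymmetric unitary matrix $\Omega$, with law invariant under $\Omega\mapsto V\Omega V^T$ for $V\in U(4)$.

The first row of $\Omega$ is uniform on the unit sphere of $\mathbb C^3$. So $u=|\Omega_{12}|^2$ has density $2(1-u)$. Unitarity gives $|\Omega_{34}|^2=u$ and $\Omega_{12}\Omega_{34}=u\operatorname{Pf}\Omega$. The factors (7.4) therefore contribute $e^{2|w|^2-4y^2u}$.

In the remaining factor, $n\mathsf C\to MM^T$. Extracting $M$ gives
$$(\det M)^4\operatorname{Pf}\begin{pmatrix}\Omega\otimes1&\hat{\mathbf N}\\-\hat{\mathbf N}^T&\Omega^*\otimes1\end{pmatrix},\qquad\hat N_i=(T-w_i)M^{-1}.$$
Here $\hat N_1=\hat N_2=-2iy\bar{\mathcal P}$ and $\hat N_3=\hat N_4=2iy\mathcal P$ have rank one. Write $\hat N_i=f_ig_i^T$, and set
$$\mathsf A_{ij}=\Omega_{ij}\,g_i^Tg_j,\qquad\mathsf B_{ij}=\bar\Omega_{ij}\,f_i^Tf_j.$$
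By a Schur complement, the square of the Pfaffian is $\det(1+\mathsf A\mathsf B^T)$. At $\hat{\mathbf N}=0$ the Pfaffian equals $1$. Hence it equals
$$1+\sum_{i<j}\mathsf A_{ij}\mathsf B_{ij}+\operatorname{Pf}\mathsf A\operatorname{Pf}\mathsf B.$$
In the sum, the pairs $12$ and $34$ contribute $-8y^2su\kappa$, and the other four contribute $8y^2s(1-u)$. The last term is $16y^4s^2(1-u/a^2)(1-u/b^2)$. So the Pfaffian is $\mathsf p(u)$.

Substituting this, (7.1) and (7.3) into (7.2) gives (1.2), up to a constant factor.

### No loss of mass, and the constant

Given $w$, the density of $a$ is proportional to $e^{-2y^2a^2}$ for every $n$. The mean self-overlap is $O(n)$ by [WCF], and $\sqrt n\|M^{-1}\|=\|Z\|\le2\sqrt{O_{ii}}$. So the set $\{\|M^{-1}\|>L\}$ has mass $O(L^{-2})$.

On $\{a,\|M^{-1}\|\le L\}$, the normalized integrand is at most
$$C(1+\|M\|)^C\det(1+MM^T/n)^{-n/2}.$$
Indeed, $n\mathsf C\le MM^T$, and the Gaussian factor in (7.2) absorbs all powers of $(1-\mathsf C)T'$. This bound decreases in $n$ and is integrable for large $n$. So no mass is lost in the limit, and the total mass at height $y$ is $\rho(y)$.

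To fix the constant, let $y\to\infty$ and rescale $a-1$, $b-1$ and $u$ by $4y^2$. The inequality $a^2b^2(1+\kappa)\ge1/2$ justifies dominated convergence. The mass of (1.2) tends to $\pi^{-1}\int_0^\infty s^{-3}e^{-1/s}ds=1/\pi$, which is also the limit of $\rho(y)$. So the constant in (1.2) is correct.

### The two asymptotics

The $s^{-3}$ tail follows from the last term of $\mathsf p$, by dominated convergence.

For $y\downarrow0$, substitute $a=a'/2y$, $b=b'/2y$, $s=v/4y^2$ and $\phi=\pi+2y\psi$. After division by $\rho(y)$, the density converges pointwise to
$$(2\pi)^{-3/2}\,\frac{(a'b')^4(1+v)^2}{v^5}\exp\Big(-\frac{(1+v)(a'^2+b'^2)+(a'b'\psi)^2}{2v}\Big).$$
Integrating over $\psi\in\mathbb R$ and $a',b'>0$ gives $\frac2\pi v^{-1/2}(1+v)^{-2}$, which has total mass one. Scheffé's lemma completes the proof. ∎

## References

[AEK] J. Alt, L. Erdős, T. Krüger, *Local inhomogeneous circular law*, arXiv:1612.07776; *Spectral radius of random matrices with independent entries*, arXiv:1907.13631.

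[ATTZ] G. Akemann, R. Tribe, A. Tsareas, O. Zaboronski, *On the determinantal structure of conditional overlaps for the complex Ginibre ensemble*, arXiv:1903.09016.

[BCG] C. Bordenave, D. Chafaï, D. García-Zelada, *Convergence of the spectral radius of a random matrix through its characteristic polynomial*, Probab. Theory Related Fields 182 (2022).

[BD] P. Bourgade, G. Dubach, *The distribution of overlaps between eigenvectors of Ginibre matrices*, arXiv:1801.01219.

[BS] A. Borodin, C. Sinclair, *The Ginibre ensemble of real random matrices and its scaling limits*, Comm. Math. Phys. 291 (2009).

[BYY] P. Bourgade, H.-T. Yau, J. Yin, *Local circular law for random matrices*, Probab. Theory Related Fields 159 (2014).

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Fluctuation around the circular law for random matrices with real entries*, arXiv:2002.02438.

[CEX] G. Cipolloni, L. Erdős, Y. Xu, *Optimal decay of eigenvector overlap for non-Hermitian random matrices*, arXiv:2411.16572.

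[CM] J. Chalker, B. Mehlig, *Eigenvector statistics in non-Hermitian random matrix ensembles*, Phys. Rev. Lett. 81 (1998).

[CXR] Z. Chen, Z. Xiao, S. Ryu, *Universal eigenvector statistics of non-Hermitian random matrices*, arXiv:2609.22079.

[DY] S. Dubova, K. Yang, *Bulk universality for complex eigenvalues of real non-symmetric random matrices with iid entries* (2024).

[E] A. Edelman, *The probability that a random real Gaussian matrix has k real eigenvalues, related distributions, and the circular law*, J. Multivariate Anal. 60 (1997).

[F] Y. Fyodorov, *On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles*, arXiv:1710.04699.

[MO] A. Maltsev, M. Osman, *Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries*, Probab. Theory Related Fields (2024).

[O1] M. Osman, *Bulk universality for real matrices with independent and identically distributed entries* (2024).

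[O2] M. Osman, *Universality for diagonal eigenvector overlaps of non-Hermitian random matrices*, arXiv:2409.16144.

[PS] R. Powers, E. Størmer, *Free states of the canonical anticommutation relations*, Comm. Math. Phys. 16 (1970).

[RR] J. Ramírez, B. Rider, *Diffusion at the random matrix hard edge*, Comm. Math. Phys. 288 (2009).

[SST] A. Sankar, D. Spielman, S.-H. Teng, *Smoothed analysis of the condition numbers and growth factors of matrices*, SIAM J. Matrix Anal. Appl. 28 (2006).

[Sz] S. Szarek, *Condition numbers of random matrices*, J. Complexity 7 (1991).

[TV] T. Tao, V. Vu, *Random matrices: universality of local spectral statistics of non-Hermitian matrices*, Ann. Probab. 43 (2015).

[Ve] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018, Chapter 11.

[Vi] G. Vianna, *Hard-edge determinant fields and second-moment universality for random matrix ratios*, arXiv:2608.27641.

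[WCF] T. Würfel, M. Crumpton, Y. Fyodorov, *Mean left-right eigenvector self-overlap in the real Ginibre ensemble*, arXiv:2310.04307.
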